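\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Rem}[Def]{Remark}
\newtheorem{Lem}[Def]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nm}{Nm}

\title{On supersingular elliptic factors and unitary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

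\begin{document}
\maketitle

\begin{abstract}
\noindent
An analogue of Elkies' theorem on supersingular primes is proved for unitary Shimura varieties of odd dimension, under conditions on the Galois action on torsion points. It is applied to a Zariski dense set of genus four curves $y^3=f(x)$ over $\Q$, which are shown to cover a supersingular elliptic curve modulo infinitely many primes.
\end{abstract}

\section{Introduction}

Let $K$ be an imaginary quadratic field with ring of integers $\cO$. Polarized abelian varieties of dimension $g$ with an $\cO$-action of signature $(g-1,1)$ are parametrized by a unitary Shimura variety of dimension $g-1$. Let $A$ be such an abelian variety, defined over $\Q$. If the reduction of $A$ at $p$ contains an $\cO$-stable elliptic curve, then this curve is ordinary when $p$ splits in $K$, and supersingular when $p$ is inert.

We study the following problem: \emph{does $A$ acquire a supersingular elliptic factor at infinitely many primes?} For odd $g$, every inert prime of good reduction gives such a factor, for a parity reason. For even $g$ and general $A$, these primes have density zero, and the Chebotarev theorem does not produce them.

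For $g=2$ and $A=E\otimes\cO$, we are asking for supersingular primes of the elliptic curve $E$. Their infinitude is Elkies' theorem \cite{El1}, \cite{El2}. His method has been extended to other modular and Shimura curves (cf.\ \cite{Ja}, \cite{BG}, \cite{LMPT}), and recently to Shimura curves of positive genus \cite{Sh}. All these results concern Shimura varieties of dimension one.

In higher dimension, Shankar, Shankar, Tang and Tayou \cite{SSTT} proved that $A$ acquires an elliptic factor at infinitely many primes (see \cite{Ta} for bad reduction). They use a height argument which goes back to Charles \cite{Ch}. It does not decide whether these primes are split or inert. As far as we know, the problem above had not been solved for any Hodge generic $A$ of even dimension $g\ge4$.

We give a criterion, valid for every even $g\geq 4$, under which one such prime implies infinitely many (Theorem \ref{main1}). As in Elkies' proof, the new primes come from the product formula for the Hilbert symbol. Class polynomials are replaced by the special divisors of Kudla and Rapoport. We make these principal modulo $2$ by Hecke operators, in the manner of Manin and Drinfeld. The sign $-1$, which Elkies finds at a real place, is supplied by a $p$-adic intersection number.

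We then verify the criterion for the curves
$$
y^3=(x^2+x+1)\Nm_{M/\Q}(x-\alpha),
$$
where $\alpha$ is an integer of a suitable cyclic quartic field $M$, for example the one of conductor $13$. These curves are Zariski dense in a three-dimensional ball quotient. Under a coprimality condition on $\alpha$, we solve the problem for almost all $\alpha$, and for every $\alpha$ in explicit classes modulo $71$ (Theorem \ref{main2}). We do not solve it for arbitrary $A$. The obstacle is described in Remark \ref{limit}.

\section{Unitary case}

\subsection{Abelian varieties of unitary type}

Let $d\equiv3\pmod4$ be positive and squarefree. We set $\delta=\sqrt{-d}$, $K=\Q(\delta)\subset\Qb$ and $G=\Gal(\Qb/\Q)$, and we denote the cyclotomic character by $\chi$. The words \emph{split} and \emph{inert} refer to $K$ unless another field is named. For each prime $p$ we fix an embedding $\Qb\to\Qb_p$ and write $W=W(\Fb_p)$.

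A principally polarized abelian variety $A/\Q$ of dimension $g$ is \emph{of unitary type} if it is given with a homomorphism $\iota:\cO\to\End(A_{\Qb})$ such that
$$
\sigma\iota(a)\sigma^{-1}=\iota(\sigma a),\qquad \iota(a)^\dagger=\iota(\bar a),\qquad
\det(T-\iota(a)\mid\Lie A_{\Qb})=(T-a)^{g-1}(T-\bar a)
$$
for $a\in\cO$ and $\sigma\in G$. Here $\dagger$ denotes the adjoint with respect to the polarizations. Throughout this section we assume that $g\ge4$ \textbf{is even}, and that $A_{\Qb}$ \textbf{contains no $\cO$-stable elliptic curve}.

Fix a positive multiple $N$ of $d$ and set $\Lambda=A[N](\Qb)$. Let $\mu\subset\Lambda$ be a free $\cO/N$-submodule of rank one, and let $\Omega$ be its $G$-orbit. Let $I$ be the set of inert primes $p\nmid N$ at which $A$ has good reduction $A_p$. For $p\in I$ we identify $\Lambda$ with $A_p[N](\Fb_p)$.

\begin{Def}
An element $\sigma\in G$ is \emph{active} if it is nontrivial on $K$ and stabilizes a member of $\Omega$. We denote by $P$ the set of $p\in I$ such that $A_p$ contains an $\cO$-stable elliptic curve $B$, defined over an extension of $\F_p$ of odd degree, with $B[N]\in\Omega$.
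\end{Def}

The Frobenius endomorphism of such a curve $B$ anticommutes with $\delta$. Its trace is therefore zero, and $B$ is supersingular.

\subsection{Special homomorphisms}\label{sec:hom}

Let $p\in P$ and choose $B$ as above. Take $\kappa=\F_{p^t}$ with $t$ odd, such that $B$ is defined over $\kappa$ and $\Gal(\Fb_p/\kappa)$ acts on $\End(A_{\Fb_p})$ through a $2$-group. Let $\varphi$ denote the Frobenius endomorphism over $\kappa$.

Let $E$ be the curve $B$ with its $\cO$-action or with the conjugate action, chosen so that $\cO$ acts on $\Lie E$ through the fixed map $\cO\to\Fb_p$. The inclusion of $B$, composed with $\varphi$ in the second case, is an $\cO$-linear map $\lambda_0:E\to A_\kappa$ with $\lambda_0(E[N])\in\Omega$. We set
$$
\widetilde L_p=\Hom_{\cO}(E_{\Fb_p},A_{\Fb_p}),\qquad
L_p=\{\lambda\in\widetilde L_p\mid\lambda\text{ is defined over }\kappa\}.
$$
The form $Q(\lambda)=\lambda^\dagger\lambda\in\Z$ is positive definite. For $\lambda,\lambda'\in L_p$, the element $\lambda^\dagger\lambda'\in\End_\cO(E)=\cO$ is Galois invariant, so it lies in $\Z$.

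The curve $E$ with its $\cO$-action lifts uniquely to $W$. For $\lambda\in\widetilde L_p\otimes\Z_p$, let $i_p(\lambda)$ be the supremum of those $n$ for which $\lambda$ lifts to a homomorphism of $p$-divisible groups over $W/p^n$. Here the lifting of $A_p$ is $A$. For $\lambda\in\widetilde L_p$, the Serre--Tate theorem allows us to use abelian schemes instead.

We consider the following conditions.
\begin{enumerate}
\item[(C1)] No active element lies in a decomposition group at $\infty$, at a prime dividing $N$, or at a prime of bad reduction.
\item[(C2)] For every active $\sigma$, the kernel of $\sigma^2+\chi(\sigma)$ on $\Lambda$ contains no free $\cO/N$-submodule of rank $3$.
\end{enumerate}

\begin{Lem}\label{local}
Assume (C2), and let $p\in P$.\\
(1) The lattice $L_p$ has rank $2$.\\
(2) The function $i_p$ is finite on $L_p\setminus\{0\}$. It is finite and locally constant on the complement of a line in $L_p\otimes\Z_p$.\\
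(3) Suppose that $p$ is odd and $B$ is defined over $\F_p$. Then all elements of $L_p$ are defined over $\F_p$, and
$$
i_p(\lambda)=\ord_p w_p(\lambda)
$$
for a linear form $w_p:L_p\otimes\Z_p\to\Z_p$. Its kernel spans a line $\ell_p\subset L_p\otimes\Q_p$ which is not defined over $\Q$.
\end{Lem}

\begin{proof}
(1) Let $r\geq1$ be the dimension of the $\cO$-stable abelian subvariety $A'\subset A_\kappa$ cut out by $\varphi^2+p^t$. By Tate's theorem, $\Hom_\kappa(E,A_\kappa)\otimes\Q$ has dimension $2r$. It is the sum of its $\cO$-linear and $\cO$-antilinear parts, and composition with $\varphi$ exchanges them. Hence $L_p$ has rank $r$. A Frobenius element $\sigma$ for $\kappa$ is active, and $\sigma^2+\chi(\sigma)$ kills the free module $A'[N]$ of rank $r$. So $r\le2$.

Since $\delta\varphi\delta^{-1}=-\varphi$, the characteristic polynomial of $\varphi$ is of the form $R(T^2)$, with $R$ monic of degree $g$ and $R(0)=p^{tg}$. The roots of $R$ are permuted by $\beta\mapsto p^{2t}/\beta$, and $-p^t$ has multiplicity $r$. The product of the roots thus has sign $(-1)^r=(-1)^g$. Therefore $r=2$.

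(2) For each $n$, the set $\{i_p\ge n\}$ is a subgroup of $L_p\otimes\Z_p$, and it is open by Drinfeld's rigidity lemma (\cite{Ka}, \S1.1). So $i_p$ is locally constant where it is finite. A nonzero $\lambda\in L_p$ with $i_p(\lambda)=\infty$ would algebraize over $W$ and give an $\cO$-stable elliptic curve in $A_{\Qb}$. Hence the $\Z_p$-module $\{i_p=\infty\}$ meets $L_p$ trivially, and its rank is at most one.

(3) The argument of (1) also applies over $\F_p$. So the elements defined over $\F_p$ form a saturated sublattice of rank $2$, which is all of $L_p$.

Let $D(E)$ be the covariant Dieudonn\'e module of $E$ over $\Z_p$. An element $\lambda\in L_p\otimes\Z_p$ induces a $\Z_p$-linear map
$$
D(E)\longrightarrow H_1^{\mathrm{dR}}(A/\Z_p)\longrightarrow\Lie(A/\Z_p).
$$
Over $W$, the action of $\delta\in\cO$ divided by the scalar $\delta\in W$ is an involution of these modules. It is Galois invariant, so it is defined over $\Z_p$. Its $(-1)$-eigenspaces $D(E)^-$ and $\Lie(A/\Z_p)^-$ have rank one, and $D(E)^-\otimes W$ is the Hodge filtration of the lifting of $E$. Let $w_p(\lambda)$ be the induced map $D(E)^-\to\Lie(A/\Z_p)^-$. As $p$ is odd, Grothendieck--Messing theory \cite{Me} shows that $\lambda$ lifts to $W/p^n$ if and only if $p^n$ divides $w_p(\lambda)$. The last assertion follows from (2).
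\end{proof}

\subsection{Special divisors}

Let $\cM$ be the moduli scheme over $\Z[1/N]$ whose $S$-points are the tuples $(s,A',\iota',\eta)$ of the following kind. The map $s:\cO\to\cO_S$ is a ring homomorphism, $A'$ is a principally polarized abelian scheme, and $\iota'$ is an $\cO$-action of signature $(g-1,1)$ with respect to $s$, with $\iota'(a)^\dagger=\iota'(\bar a)$. Finally, $\eta:\Lambda\to A'[N]$ is an $\cO$-linear isomorphism.

The image $\Gamma$ of $G$ in $\Aut(\Lambda)\times\Aut(\cO)$ acts on $\cM$ on the right by
$$
(s,A',\iota',\eta)\gamma=(s\circ\gamma,\ A',\ \iota'\circ\gamma,\ \eta\circ\gamma).
$$
The abelian variety $A$, with $\eta=\mathrm{id}$, defines a point $x\in\cM(\Qb)$ satisfying
\begin{equation}\label{galois}
\sigma(x)=x\sigma\qquad(\sigma\in G).
\end{equation}
Let $G_F\subset G$ be the stabilizer of $\mu$, let $F$ be its fixed field, and let $H$ be its image in $\Gamma$. Let $\cM'$ be obtained from $\cM$ by inverting all split primes.

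For $m\ge1$, let $\cZ(m)\to\cM'$ classify the pairs $(E',\lambda)$, where $E'$ is an elliptic curve with an $\cO$-action inducing $s$ on its Lie algebra, and $\lambda:E'\to A'$ is an $\cO$-linear homomorphism such that
$$
\lambda^\dagger\lambda=m,\qquad\lambda(E'[N])=\eta(\mu),\qquad
\lambda\text{ is injective on }E'[q]\text{ for all split primes }q.
$$
These pairs have no nontrivial automorphisms. The last two conditions are open and closed in the usual Kudla--Rapoport divisor, and the moduli stack of the curves $E'$ is proper and \'etale over $\cO[1/N]$. We can therefore use the following facts.

\begin{Thm}\label{KR}
{\rm (Kudla--Rapoport \cite{KR}, \S2; Howard \cite{Ho}, \S3.2)}
The scheme $\cM$ is smooth and of finite type over $\Z[1/N]$, and $\cZ(m)\to\cM'$ is finite and unramified. If $z$ is a geometric point of $\cZ(m)$ over $y$, then its complete local ring is the quotient of that of $y$ by one nonzero element $f_z$.
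\end{Thm}

We denote by $Z(m)$ the divisor on $\cM'$ whose equation at $y$ is $\prod_zf_z$. It is $H$-invariant, since $\gamma\in H$ can be composed with the $\cO$-action on $E'$ as well.

Let $q=\fq\bar\fq$ be a split prime not dividing $N$. A \emph{neighbour} of a point $A'$ of $\cM'$ is a point $A''$ with an $\cO$-linear quasi-isogeny $A'\to A''$ which respects the polarizations and level structures, is an isomorphism away from $q$, and makes $T_\fq A'\cap T_\fq A''$ of index $q$ in both Tate modules. By duality, the last condition is unchanged if $\fq$ is replaced by $\bar\fq$. The neighbours thus define an $H$-equivariant finite \'etale correspondence $T(q)$ on $\cM'$.

\begin{Lem}\label{hecke}
There are integers $a_q,b_q$ such that, for all $m$ prime to $q$,
$$
T(q)Z(m)=Z(q^2m)+a_qZ(qm)+b_qZ(m).
$$
\end{Lem}

\begin{proof}
A branch of the left side at $A'$ is given by a neighbour $A''$ and a point $(E'',\lambda'')$ of $\cZ(m)$ over it. Changing $E''$ by a $q$-power quasi-isogeny, we obtain a unique pair $(E',\lambda)$ for $A'$ with $\lambda$ injective on $E'[q]$. The two pairs have the same deformation locus, because $q$ is invertible.

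The pair $(E',\lambda)$ determines, up to units, a primitive vector $v$ of $X=T_\fq A'\cong\Z_q^g$ and a primitive vector $\xi$ of its dual $T_{\bar\fq}A'$. We have $\lambda^\dagger\lambda=q^em$ with $e=\ord_q\xi(v)$. The multiplicity of the branch $(E',\lambda)$ is the number of neighbouring lattices $X''$ which are the direct sum of their intersections with $\Q_qv$ and $\ker\xi$. This number depends only on $e$, because $\mathrm{GL}(X)$ is transitive on the pairs $(\Q_qv,\ker\xi)$ with given $e$. Since $qX\subset X''\subset q^{-1}X$, it is zero for $e\geq3$. For $e=2$ we must have $q^{-1}v\in X''$ and $\xi(X'')\subset q\Z_q$. The only such neighbour is
$$
X''=\Z_q\,q^{-1}v+\{y\in X\mid\xi(y)\equiv0\bmod q\},
$$
and it has the required property.
\end{proof}

\subsection{Supersingular elliptic factors}

We can now state the criterion.

\begin{Thm}\label{main1}
Let $A/\Q$ be of unitary type and of even dimension $g\geq 4$, with no $\cO$-stable elliptic curve over $\Qb$. Assume (C1) and (C2). Suppose that there is an odd prime $p_0\in P$, with $B$ defined over $\F_{p_0}$, satisfying the following conditions.
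\begin{enumerate}
\item[(C3)] The Frobenius element at $p_0$ acts by the same scalar on the groups $\mu'[\delta]\cong\Z/d$, for all $\mu'\in\Omega$ which it stabilizes.
\item[(C4)] The line $\ell_{p_0}$ is not isotropic for $Q$.
\end{enumerate}
Then $P$ is infinite. In particular, $A_{\Fb_p}$ contains a supersingular elliptic curve for infinitely many primes $p$.
\end{Thm}

\begin{Rem}
Condition (C4) is automatic if $L_{p_0}\otimes\Q_{p_0}$ is anisotropic. This depends only on the reduction of $A$ at $p_0$.
\end{Rem}

\begin{proof}
Let $\mathcal D$ be the group of $H$-invariant divisors on $\cM'$ whose support contains no $\Qb$-point with abelian variety isogenous to $A$ compatibly with the $\cO$-action or its conjugate. This group contains all $Z(m)$ and is stable under all $T(q)$.

For $p\in I$, the conjugates of $x$ extend to $W$-points of $\cM'$. For $D\in\mathcal D$, let $(D\cdot\sigma(x))_p$ be the valuation of a local equation of $D$ at $\sigma(x)$. By \eqref{galois}, it depends only on the coset $\sigma G_F$. It vanishes for almost all $p$. We set
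$$
\varepsilon(D)=\sum_{p\in I}\ \sum_{\sigma\in G/G_F}(D\cdot\sigma(x))_p\bmod2,\qquad c(m)=\varepsilon(Z(m))\in\F_2.
$$
The proof consists of three steps:\\
(i)\ \ $c(m)$ satisfies Hecke relations,\\
(ii)\ \ $c(m)$ is a weighted count of representations by the lattices $L_p$, $p\in P$,\\
(iii)\ \ these two facts are incompatible if $P$ is finite.
\medskip

We begin with (i). Let $f$ be an $H$-invariant rational function with $\mathrm{div}(f)\in\mathcal D$. By \eqref{galois}, we have $f(x)\in F^\times$. Put $y=\Nm_{F/\Q}f(x)$. If $v$ is one of the places in (C1), then $K$ embeds in $F_w$ for every place $w$ of $F$ above $v$. Hence
$$
(y,-d)_v=\prod_{w\mid v}(f(x),-d)_w=1 .
$$
The symbol is also trivial at the split primes, and $(y,-d)_p=(-1)^{\ord_py}$ for $p\in I$. The product formula gives
\begin{equation}\label{recip}
\varepsilon(\mathrm{div}(f))=\sum_{p\in I}\ord_py=0\quad\text{in }\F_2 .
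\end{equation}

Let $\mathcal C$ be the quotient of $\mathcal D$ by these divisors $\mathrm{div}(f)$. We claim that $\mathcal C$ is finitely generated. A regular scheme of finite type over $\Z$ has finitely generated Picard group and unit group (\cite{La}, Ch.~2, \S7; \cite{Kah}). Consider the group of $H$-invariant divisors on $\cM$, modulo divisors of $H$-invariant functions. It maps to $\mathrm{Pic}(\cM)$, and the kernel embeds in $H^1(H,\cO(\cM)^\times)$. So it is finitely generated. It surjects onto the corresponding group for $\cM'$, which contains $\mathcal C$. This proves the claim.

By \eqref{recip}, $\varepsilon$ factors through the finite group $\mathcal C/2\mathcal C$. The operators $T(q)$ act on this group, since they act on invariant functions by the norm. In any infinite set of split primes, we can therefore find $q\neq q'$ for which $T(q)$ and $T(q')$ act in the same way. By Lemma \ref{hecke},
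\begin{equation}\label{relation}
c(q^2m)+a_qc(qm)+b_qc(m)=c(q'^2m)+a_{q'}c(q'm)+b_{q'}c(m)
\end{equation}
for all $m$ prime to $qq'$.
\medskip

We turn to (ii). Let $p\in I$. By \eqref{galois} and Theorem \ref{KR}, its contribution to $c(m)$ is a sum over the pairs $(E',\lambda')$ for $A_{\Fb_p}$ as in the definition of $\cZ(m)$, where now $\lambda'(E'[N])$ may be any member of $\Omega$. Each pair is weighted by the largest $n$ such that it lifts to $W/p^n$. Since $A$ is defined over $\Z_p$, Frobenius permutes these pairs and preserves their weights. An orbit of odd length forces $p\in P$. So the primes outside $P$ contribute zero.

Let $p\in P$. By the theory of complex multiplication, each $E'$ is of the form $E\otimes_\cO\mathfrak b$ for a fractional ideal $\mathfrak b$. Hence the rule
$$
(E',\lambda')\longmapsto Y=\lambda'\circ\Hom_\cO(E,E')
$$
identifies isomorphism classes of pairs with $\lambda'\ne0$ and $\cO$-submodules $Y\subset\widetilde L_p$ of rank one. For $0\neq\lambda\in Y$ we have $Q(\lambda)=[Y:\cO\lambda]\,\lambda'^\dagger\lambda'$.

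The group $\Gal(\Fb_p/\kappa)$ acts on $\widetilde L_p$ through a $2$-group. Modulo $2$, we need only count the stable modules $Y$. The Frobenius of $\kappa$ acts on such a module by an antilinear isometry, which is an involution because the rank is one. Write $Y\cap L_p=\Z\lambda$. Then $Y=\fa^{-1}\lambda$, where the ideal $\fa$ is stable under conjugation and is divisible by no rational prime. So $\fa$ divides $\delta$, and it is determined by its norm $e\mid d$.

Conversely, let $e\mid d$ and $\lambda\in L_p$. Set $\psi_{p,e}(\lambda)=1$ if $\fa^{-1}\lambda\subset\widetilde L_p$ and the corresponding pair has $\lambda'(E'[N])\in\Omega$, and set $\psi_{p,e}(\lambda)=0$ otherwise. This depends only on $\lambda\bmod dN$. For a split prime $q$, the map $\lambda'$ is injective on $E'[q]$ exactly when $\lambda\notin qL_p$, because Frobenius exchanges $\fq$ and $\bar\fq$. We obtain
\begin{equation}\label{formula}
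c(m)=\sum_{p\in P}\ \sum_{e\mid d}\ \sideset{}{^*}\sum_{\substack{\lambda\in L_p/\pm1\\ Q(\lambda)=em}}\psi_{p,e}(\lambda)\,i_p(\lambda)\bmod2 .
\end{equation}
The asterisk means that $\lambda$ is divisible by no split prime.

At $p_0$ we have $\psi_{p_0,1}(\lambda_0)=1$. We check that $\psi_{p_0,e}=0$ for $e\neq1$. By Lemma \ref{local} (3), the pair attached to $\fa^{-1}\lambda$ is defined over $\F_{p_0}$, with $E'=E/E[\fa]$. Let $\mathfrak d$ be a prime factor of $\fa$. Multiplication by $\delta$ maps $E'[\mathfrak d]=E[\mathfrak d^2]/E[\mathfrak d]$ isomorphically onto $E[\mathfrak d]$, and it anticommutes with Frobenius. So Frobenius acts on these two groups by opposite scalars. As $d$ is odd, (C3) shows that $\lambda'(E'[N])\notin\Omega$.
\medskip

Step (iii) is the content of the next lemma.

\begin{Lem}\label{key}
Assume that $P$ is finite. Let $k$ be the imaginary quadratic field whose norm form is similar to $L_{p_0}\otimes\Q$. If $q\ne q'$ are sufficiently large primes which split in $K$ and in $k$, then \eqref{relation} fails for some $m$ prime to $qq'$.
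\end{Lem}

\noindent{\it Proof of the lemma.}
We index the inner sums in \eqref{formula} by $j=(p,e)$, and write $p_j=p$, $L_j=L_p$, $Q_j=Q/e$, $\psi_j=\psi_{p,e}$. The only index with $p_j=p_0$ that we need is $(p_0,1)$, and we call it $0$. By Lemma \ref{local} (1), we may identify $L_j\otimes\Q$ with an imaginary quadratic field $k_j$, so that $Q_j=t_j\Nm$ with $t_j\in\Q^\times$. Thus $k_0=k$.

Let $S$ be a finite set of primes, containing $P$ and the divisors of $N$, outside which each $t_j$ is a unit and each $L_j$ agrees with $\cO_{k_j}$. For each $j$ with $k_j\neq k$, choose a prime $r_j\notin S$ which splits in $k$ and is inert in $k_j$. We take $q,q'$ outside $S$, different from the $r_j$, and such that $\ell_{p_0}$ is defined over neither $\Q(\sqrt q)$ nor $\Q(\sqrt{q'})$. The last requirement excludes at most one prime, since $\ell_{p_0}$ is not defined over $\Q$.

By the Chinese remainder theorem, there is a primitive vector $\xi_0\in L_0$ with the following properties.
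\begin{enumerate}
\item[(a)] $\psi_0(\xi_0)=1$.
\item[(b)] The valuations of $\xi_0$ at the two primes of $k$ above $r_j$, $q$ and $q'$ are $(1,0)$, $(2,0)$ and $(0,0)$, respectively.
\item[(c)] $\xi_0u\in\ell_{p_0}\cap(L_0\otimes\Z_{p_0})$ for some $u\in(\cO_k\otimes\Z_{p_0})^\times$.
\end{enumerate}
For (c), take $\xi_0$ sufficiently close to a primitive vector of $\ell_{p_0}$. That vector is invertible in $k\otimes\Q_{p_0}$ by (C4).

Put $m_0=Q_0(\xi_0)/q^2$. We test \eqref{relation} at $m=m_0\Nm\pi$, where $\pi\in\cO_k$ has large prime norm. The difference of its two sides is
$$
\Delta(\pi)=\sum_{n\in\{1,q,q^2,q',q'^2\}}\gamma_n\,c(nm_0\Nm\pi),\qquad\gamma_n\in\F_2,\quad\gamma_{q^2}=1 .
$$
An index with $k_j\neq k$ contributes nothing, because $r_j$ divides $nm$ exactly once. Suppose that $k_j=k$. Each $\lambda\in L_j$ with $Q_j(\lambda)=nm$ is uniquely of the form $\xi\pi$ or $\xi\bar\pi$, where
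$$
\xi\in\cO_kL_j,\qquad Q_j(\xi)=nm_0 .
$$
These $\xi$ form a finite set independent of $\pi$. A prime outside $S$ divides $\lambda$ if and only if it divides $\xi$. Consequently,
\begin{equation}\label{finite}
\Delta(\pi)=\sum_{j,\,\pm\xi}\gamma_{j,\xi}\bigl(\theta_j(\xi\pi)+\theta_j(\xi\bar\pi)\bigr),
\end{equation}
with constants $\gamma_{j,\xi}\in\F_2$ and $\gamma_{0,\xi_0}=1$. Here $\theta_j(\lambda)=\psi_j(\lambda)i_{p_j}(\lambda)$ if $\lambda$ lies in $L_j$ and is divisible by no split prime in $S$, and $\theta_j(\lambda)=0$ otherwise.

We now let $\pi$ vary in $U=\prod_{r\in S}(\cO_k\otimes\Z_r)^\times$. By Lemma \ref{local} (2), each term of \eqref{finite} is locally constant as long as the $p_j$-component of $\pi$ avoids a certain line. Choose $\pi_*\in U$ with $p_0$-component $u$. Take its other components close to $1$, and off the lines belonging to the terms with $j\neq0$. Then, for $\pi$ near $\pi_*$,
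$$
\theta_0(\xi_0\pi)=\ord_{p_0}w_{p_0}(\xi_0\pi).
$$

We claim that all other terms are constant near $\pi_*$. Only $j=0$ remains to be considered. Suppose that $\xi u\in\ell_{p_0}$. Then $\xi$ is a rational multiple of $\xi_0$, and comparing norms gives $\pm\xi\in\{\xi_0,\ \xi_0/q,\ q'\xi_0/q\}$. By (b), the last two are not integral at $q$. So $\xi=\pm\xi_0$.

Suppose next that $\xi\bar u\in\ell_{p_0}$. The $\Q$-linear map $z\mapsto\xi\xi_0\bar z$ of $k$ sends $\xi_0u$ to $\Nm(\xi_0)\xi\bar u$, so it has $\ell_{p_0}$ as an eigenline. This map has trace zero, and its square is the scalar $\Nm(\xi\xi_0)\in n\Q^{\times2}$. Hence $\ell_{p_0}$ is defined over $\Q(\sqrt n)$, which we have excluded. This proves the claim.

Near $\pi_*$ we therefore have
$$
\Delta(\pi)=\text{constant}+\ord_{p_0}w_{p_0}(\xi_0\pi)\bmod 2 .
$$
The nonzero linear form $w_{p_0}(\xi_0\pi)$ vanishes at $\pi_*$. So its valuation takes both parities in every neighbourhood of $\pi_*$, and $\Delta=1$ on a nonempty open subset of $U$. By the Chebotarev theorem for the ray class fields of $k$, this subset contains elements of $\cO_k$ of arbitrarily large prime norm. \hfill$\square$
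\medskip

By (i), there are arbitrarily large primes $q\neq q'$, split in $K$ and in $k$, for which \eqref{relation} holds. Lemma \ref{key} then shows that $P$ cannot be finite.
\end{proof}

\begin{Rem}\label{limit}
Condition (C2) is a real restriction on the Galois image. Without it, some $L_p$ may have rank at least $4$. The number of terms in \eqref{finite} would then grow with $\pi$, and we do not know how to control the parity of their sum. In particular, our method does not treat the general curve $y^3=f(x)$ for which $f$ has Galois group $S_6$.
\end{Rem}

\section{Genus four case}

In this section $d=N=3$, and $\cO=\Z[\omega]$ with $\omega^2+\omega+1=0$.

\subsection{Cyclic trigonal curves}

Let $M$ be a cyclic quartic field all of whose ramified primes are congruent to $1$ modulo $3$, and let $\tau$ generate $\Gal(M/\Q)$. Let $\mathcal Q$ be the set of primes which are inert in both $M$ and $K$. It has density $1/4$.

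We call $\alpha\in\cO_M$ \emph{admissible} if $\alpha-\tau^2\alpha$ is divisible by no prime in $\mathcal Q$. As $\alpha-\tau^2\alpha$ runs through a lattice of rank two, the admissible elements have density $\prod_{p\in\mathcal Q}(1-p^{-2})>0$. Densities in $\cO_M\cong\Z^4$ are taken with respect to growing cubes.

For admissible $\alpha$, we consider the smooth projective curve of genus four
$$
C_\alpha:\ y^3=f(x),\qquad f(x)=(x^2+x+1)\prod_{i=0}^3(x-\tau^i\alpha),
$$
and its Jacobian $J_\alpha$. The curve has good reduction at each $p\neq3$ for which $f\bmod p$ is separable. Its regular differentials have the basis
\begin{equation}\label{diff}
dx/y,\qquad dx/y^2,\quad x\,dx/y^2,\quad x^2dx/y^2 .
\end{equation}
So one of the automorphisms $y\mapsto\omega^{\pm1}y$ makes $J_\alpha$ an abelian variety of unitary type, with signature $(3,1)$.

We number the roots of $f$ as $\alpha,\tau\alpha,\tau^2\alpha,\tau^3\alpha,\omega,\bar\omega$. Then $\Gal(MK/\Q)$ is generated by $(1234)$ and $(56)$. Divisors supported on the six ramification points give an isomorphism of Galois modules (cf.\ \cite{PS}, \S6)
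\begin{equation}\label{torsion}
J_\alpha[\delta]\cong\Bigl\{(a_i)\in\F_3^6\Bigm|\sum a_i=0\Bigr\}\Big/\F_3(1,\dots,1).
\end{equation}

For $p\in\mathcal Q$, the element $\alpha$ generates $\cO_M/p=\F_{p^4}$. Hence $f\bmod p$ is separable, and it has two factorizations $f=f_1f_2$ into monic cubics over $\F_{p^2}$ which are conjugate to each other. We regard $f_1$ and $f_2$ as binary forms. For odd $p\in\mathcal Q$, we say that $\alpha$ is \emph{special at} $p$ if, for one of these factorizations, the span of $f_1$ and $f_2$ contains the cube of a nonzero linear form over $\F_p$.

\begin{Lem}\label{seed}
Let $\alpha$ be admissible and special at $p$. Then $C_\alpha\bmod p$ has an equivariant map of degree $3$ to a curve of genus one over $\F_p$. Let $B$ be the resulting elliptic curve in $J_\alpha\bmod p$, and put $\mu=B[3]$. Then (C1), (C2) and (C3) hold with $p_0=p$.
\end{Lem}

\begin{proof}
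The span of $f_1$ and $f_2$ has a basis $a,l^3$ over $\F_p$. So $f=\Phi(a,l^3)$ for an irreducible binary quadratic form $\Phi$. The map
\begin{equation}\label{cover}
(x,y)\longmapsto(t,Y)=(a/l^3,\ y/l^2)
\end{equation}
has degree $3$ onto the genus one curve $Y^3=\Phi(t,1)$. It is ramified and of prime degree, so the pull-back of Jacobians is injective. Its image $B$ is $\cO$-stable. Pulling back the difference of the two points with $Y=0$, we see that $B[\delta]$ is spanned by one of
$$
v=(1,-1,1,-1,1,-1),\qquad v'=(1,-1,1,-1,-1,1).
$$

Both $(1234)$ and $(56)$ exchange the lines $\F_3v$ and $\F_3v'$. Hence $\mu'[\delta]$ is one of these lines for every $\mu'\in\Omega$, and every active element $\sigma$ induces $(1234)^{\pm1}(56)$. This permutation acts by $-1$ on $v$ and on $v'$, which gives (C3).

On \eqref{torsion}, the operator $\sigma^2+\chi(\sigma)$ equals $(13)(24)-1$, and its kernel has dimension $2$. A free $\cO/3$-submodule of rank $3$ meets $J_\alpha[\delta]$ in dimension $3$. This gives (C2).

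For (C1), we determine which decomposition groups in $\Gal(MK/\Q)$ contain $(1234)(56)$. The group at $\infty$ has order $2$. The primes ramified in $M$ split in $K$. The discriminant of the real quadratic subfield of $M$ is a product of primes congruent to $1$ modulo $3$, so $3$ splits in that subfield. Only the primes in $\mathcal Q$ remain, and $C_\alpha$ has good reduction at all of them.
\end{proof}

Condition (C4) requires a further argument, which is given in \S\ref{sec:density}.

\begin{Lem}\label{density}
For each odd $p\in\mathcal Q$, there is a compact open set $U_p\subset\cO_M\otimes\Z_p$ of measure at least $1/(3p)$ with the following property. Every admissible $\alpha\in U_p$ is special at $p$, and $i_p$ is finite on the nonzero isotropic vectors of $L_p\otimes\Z_p$.
\end{Lem}

\subsection{Supersingular elliptic quotients}

For these curves the criterion takes the following form.

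\begin{Thm}\label{main2}
Consider the assertion
\begin{itemize}
\item[$(*)$] for infinitely many primes $p$, the curve $C_\alpha\bmod p$ has a nonconstant map to a supersingular elliptic curve over $\Fb_p$.
\end{itemize}
(1) The assertion $(*)$ holds for all admissible $\alpha\in\cO_M$ outside a set of density zero.\\
(2) Assume that $71$ is inert in $M$, as it is for the quartic subfield of $\Q(\zeta_{13})$. Then $(*)$ holds for every admissible $\alpha$ such that $\beta=2\alpha+1$ satisfies
$$
3\beta^4+6\beta^2+7\equiv0\pmod{71}.
$$
This congruence defines four residue classes, and their admissible elements have positive density.
\end{Thm}

\begin{proof}
If $J_\alpha$ contains an $\cO$-stable elliptic curve over $\Qb$, then almost all primes $p\equiv2\pmod3$ have the required property. We assume that it contains none.

(1) If $\alpha\in U_p$ for some $p$, then Lemmas \ref{seed} and \ref{density} give all the hypotheses of Theorem \ref{main1}. By the Chinese remainder theorem, the set of $\alpha$ lying in no $U_p$ has upper density at most
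$$
\prod_{p\in\mathcal Q,\ p\neq2}\Bigl(1-\frac1{3p}\Bigr)=0 .
$$

(2) Let $p=71$. The numbers $2,3,5$ are squares modulo $p$, while $-1$ and $7$ are not. Put $X=2x+1$ and $b=-1-\frac23\delta\in\F_{p^2}$. Then
$$
3X^4+6X^2+7=3(X^2-b)(X^2-\bar b).
$$
The norm of $b$ is $7/3$, so $b$ is not a square in $\F_{p^2}$. The quartic is therefore irreducible over $\F_p$, and its four roots generate $\cO_M/p$. This proves the last sentence of (2).

Up to a constant, $f\bmod p$ is the product of
$$
f_1=(X-\delta)(X^2-b)=(X^3+X+2)+\delta\bigl(-X^2+\tfrac23X-1\bigr)
$$
and its conjugate. The identity
$$
(X^3+X+2)+3\bigl(-X^2+\tfrac23X-1\bigr)=(X-1)^3
$$
shows that $\alpha$ is special at $p$. By Lemma \ref{seed}, only (C4) remains to be checked.

The automorphism $y\mapsto\omega y$ acts on $dt/Y^2$ as it does on the last three forms in \eqref{diff}. Hence, in the notation of \S\ref{sec:hom}, $\lambda_0$ is the pull-back under \eqref{cover}, and $Q(\lambda_0)=3$. The involution $X\mapsto-X$ of $C_\alpha\bmod p$ is defined over $\F_p$ and commutes with $\cO$. It carries $\lambda_0$ to a vector $\lambda_1\in L_p$ with $Q(\lambda_1)=3$. It acts on the roots by $(13)(24)(56)$, and so it exchanges $v$ and $v'$. Thus $\lambda_0$ and $\lambda_1$ are linearly independent.

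Their Gram matrix is integral and positive definite, with both diagonal entries equal to $3$. Its determinant is $9$, $8$ or $5$. Since none of $-9,-8,-5$ is a square modulo $71$, the space $L_p\otimes\Q_p$ is anisotropic. So Theorem \ref{main1} applies.
\end{proof}

\begin{Rem}
(1) The curves $y^3=f(x)$ with $\deg f=6$ are parametrized by an open subset of a three-dimensional ball quotient \cite{DM}. The curves in each part of Theorem \ref{main2} are Zariski dense in it. Indeed, a set of positive density in $\cO_M$ is Zariski dense in the space of the first four roots.\\
(2) For almost all $\alpha$, the Jacobian $J_\alpha$ is absolutely simple and the primes in $(*)$ have density zero. To see this, fix a prime $l$. By \cite{DM} and Hilbert irreducibility (\cite{Se1}, \S\S10.6, 13), outside a set of $\alpha$ of density zero the $l$-adic monodromy group contains $\mathrm{SL}_4$, acting through the standard representation and its dual. This gives absolute simplicity.

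A supersingular factor at $p$ forces $\mathrm{Frob}_p^2/p$ to have a root of unity of bounded order as an eigenvalue. This is a proper closed condition on each $K$-linear coset of $\mathrm{SL}_4$. On an antilinear coset, the eigenvalues are, up to sign, those of $Y^{-1}\,{}^tY$, where $Y$ runs through the $4\times4$ matrices of fixed determinant. They have the form $u^{\pm1},u'^{\pm1}$ with $u,u'$ arbitrary. So the condition is again proper, and the density is zero by the Chebotarev theorem \cite{Se2}.
\end{Rem}

\subsection{Proof of Lemma \ref{density}}\label{sec:density}

We first count the special classes modulo $p$. Consider the pairs $(h,l)$, where $h$ is a monic irreducible quadratic polynomial over $\F_{p^2}$, $l$ is a nonzero linear form over $\F_p$ up to scalars, and $l^3$ lies in the span of $(x-\omega)h$ and its conjugate.

Suppose that $l$ vanishes at $\infty$. The condition says that the coefficients of $x^2$ and $x$ in $(x-\omega)h$ lie in $\F_p$. Equivalently,
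$$
h=x^2+(\omega+a)x+\omega(\omega+a)+b\qquad(a,b\in\F_p).
$$
The discriminant of this polynomial is
$$
(a^2+3-4b)+(3-2a)\omega,
$$
which takes each value in $\F_{p^2}$ exactly once. So $(p^2-1)/2$ of these polynomials are irreducible.

The stabilizer of $\omega$ in $\mathrm{PGL}_2(\F_p)$ is transitive on $\mathbb P^1(\F_p)$. Hence there are $(p+1)(p^2-1)/2$ pairs $(h,l)$. Each $h$ occurs at most twice, since the cubes of three pairwise non-proportional linear forms are linearly independent. Each $h$ has two roots in $\F_{p^4}=\cO_M/p$, and these are special. The special classes therefore have measure at least
$$
\frac{(p+1)(p^2-1)}{2p^4}\geq\frac1{2p}.
$$

Fix one special class, and let $\alpha$ vary in it inside $\cO_M\otimes\Z_p$. The reduction of $J_\alpha$, the curve $B$ and the binary lattice $L_p$ stay fixed. The space $L_p\otimes\Q_p$ has at most two isotropic lines. Let $\lambda$ be a primitive vector on one of them. We show that the closed set of $\alpha$ with $w_p(\lambda)=0$ has measure zero.

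The deformation space of the reduction, with its polarization and $\cO$-action, is $\mathrm{Spf}\,W[[t_1,t_2,t_3]]$. The locus where $\lambda$ lifts is a closed formal subscheme. By Grothendieck--Messing theory, the $W$-points of the deformation space correspond to the liftings of the Hodge hyperplane in the $(-1)$-eigenspace of the Dieudonn\'e module. The homomorphism $\lambda$ lifts exactly when this hyperplane contains $\lambda(D(E)^-)$. This module is nonzero, because $E[p^\infty]$ is simple. So some lifting fails to contain it, and the locus is contained in the zero set of a nonzero power series.

The map from the deformation space of the six branch points to $\mathrm{Spf}\,W[[t_1,t_2,t_3]]$ is an isomorphism. Indeed, by \eqref{diff}, its cotangent map is the multiplication
$$
\langle dx/y\rangle\otimes\langle dx/y^2,\ x\,dx/y^2,\ x^2dx/y^2\rangle
\longrightarrow\{a(x)\,dx^2/f(x)\mid\deg a\le2\},
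$$
which is bijective. Moreover, the map from the first four roots to the moduli of six points is smooth, and these roots are linear coordinates on $\cO_M\otimes W$. Our power series thus pulls back to a nonzero convergent power series in $\alpha$ on the residue class. Its zero set has measure zero.

We remove these finitely many closed sets of measure zero from the union of the special classes. What remains is open and has measure at least $1/(2p)$. It contains a compact open set $U_p$ of measure at least $1/(3p)$, and this set has the required property. \hfill$\square$

\end{document}
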